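\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{Steinberg tensor products without a good filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donkin conjectured in 1990 that the tensor product of the Steinberg module with a module having a good $p$-filtration has a good filtration. Equivalently, $\St\otimes L(\lambda)$ should be a tilting module for every restricted weight $\lambda$. We show that this is false in every odd characteristic $p$, by giving explicit weights for the groups $\Sp_{2n}$ with $n\ge 3p-2$. The smallest of our examples is $\Sp_{14}$ in characteristic $3$. Along the way we show that, for $\Sp_{2p}$, the tilting module conjecture fails and Jantzen's question on $p$-filtrations has a negative answer. The proof applies homomorphisms from a projective-injective tilting object of the Frobenius kernel, and compares a truncated highest weight category with one of its quotients.
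\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to settle the remaining half of a conjecture of Donkin. Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $K$ of characteristic $p$, with Coxeter number $h$, Frobenius kernel $G_1$ and Steinberg module $\St$. A \emph{good filtration} of a $G$-module has factors $\nabla(\nu)$. A \emph{good $p$-filtration} has factors $L(\kappa)\otimes\nabla(\nu)^{(1)}$ with $\kappa$ restricted. Weyl filtrations and Weyl $p$-filtrations are defined dually.

Four statements have guided the comparison of $G$-modules with $G_1$-modules:
\begin{enumerate}
\item Every Weyl module has a Weyl $p$-filtration.
\item For restricted $\kappa$, the tilting module $T(2(p-1)\rho+w_0\kappa)$ is indecomposable over $G_1$.
\item If $\St\otimes M$ has a good filtration, then $M$ has a good $p$-filtration.
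\item If $M$ has a good $p$-filtration, then $\St\otimes M$ has a good filtration.
\end{enumerate}
The first is a question of Jantzen \cite{Jan80}. The second is Donkin's \emph{tilting module conjecture} \cite{Don}. The last two form Donkin's \emph{$p$-filtration conjecture} of 1990; see \cite{And01,KN}.

Bendel, Nakano, Pillen and Sobaje disproved (1), (2) and (3) for $G_2$ in characteristic $2$ \cite{BNPS1}. They later found counterexamples in all types other than $A_n$ and $B_2$, in characteristic $2$ or $3$ \cite{BNPS2}. Statement (4) is a consequence of (2) by \cite{KN}, but none of these examples contradicts it. To the best of our knowledge it has remained open.

\subsection{Tensoring with the Steinberg module}
By \cite{And01,KN}, statement (4) is equivalent to its special case in which $M$ is a restricted simple module.

\begin{conj}[Donkin]
For every restricted weight $\kappa$, the module $\St\otimes L(\kappa)$ has a good filtration.
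\end{conj}

This is known for $p\ge 2h-2$ \cite{And01}. It is also known for $p\ge 2h-4$, for groups of rank two, and in a number of other cases \cite{KN,BNPS0}.

Let $p$ be odd. Our examples are built from two restricted weights of $\Sp_{2p}$:
\begin{equation}\label{eq:weights}
\begin{aligned}
\mu&:=(p-2)(\omega_1+\omega_3+\dots+\omega_{p-2})+\tfrac{p-3}{2}\,\omega_p,\\
\lambda&:=\mu+\omega_1+(p-2)\omega_2+\omega_3 .
\end{aligned}
\end{equation}
Our main result, proved in Section \ref{sec:higher}, is:

\begin{thm}\label{thm:main}
Let $p$ be odd and let $G=\Sp_{2n}$ with $n\ge 3p-2$. Let $\lambda^+$ be any restricted weight whose last $p$ coefficients, in the basis of fundamental weights, are those of $\lambda$. Then $\St\otimes L(\lambda^+)$ does not have a good filtration.
\end{thm}

Thus statement (4) fails in every odd characteristic. For instance, it fails for the module $L(2\omega_5+\omega_6+\omega_7)$ of $\Sp_{14}$ in characteristic $3$.

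\subsection{The tilting module conjecture}
The first step of the proof takes place in rank $p$, and it has consequences of its own (see Section \ref{sec:consequences}).

\begin{thm}\label{thm:second}
Let $p$ be odd and let $G=\Sp_{2p}$.
\begin{enumerate}
\item[(a)] The tilting module $T(2(p-1)\rho-\mu)$ is decomposable over $G_1$.
\item[(b)] The Weyl module $\Delta(\lambda+\omega_2)$ does not have a Weyl $p$-filtration.
\end{enumerate}
\end{thm}

For $p=3$, the failure of (1) and (2) for $\Sp_6$ is due to \cite{BNPS2}, and this is the closest earlier work. We know of no earlier counterexample with $p\ge5$. The tilting module conjecture holds for $p\ge 2h-4$ \cite{BNPS3}, and Theorem \ref{thm:second} shows that it can fail at $p=h/2$. Hence a lower bound on $p$ that is valid in all types must grow linearly with $h$. By Theorem \ref{thm:main}, the same is true for (4).

\subsection{The method}
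Our method is related to work of Bellamy and Thiel \cite{BT}. They study a self-injective graded algebra with triangular decomposition, such as the distribution algebra of $G_1$, through the endomorphisms of a projective-injective tilting object. These form the \emph{core} of the algebra. They then obtain information by cutting the highest weight category down to finite subquotients. We use a variant of the first idea, though none of their theorems, and our truncation resembles the second.

Our tilting object is $\St\otimes Y$, for a suitable tilting module $Y$, and the associated functor is
\[
\Psi=\Hom_{G_1}(\St\otimes Y,-)^{(-1)} .
\]
For a simple module $L$ with restricted highest weight, the nonzero weight spaces of $\Psi(L)$ are simple modules for the graded endomorphism algebra of $\St\otimes Y$. They assemble into a $G$-module, and Donkin's conjecture predicts that this module is tilting.

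In rank $p$ we show that $\Psi(L(\lambda))$ meets a Weyl module $\Delta(\omega_2)$ in its radical. The relevant category in rank $p$ is a quotient of a truncated category in rank $n$, so the same configuration exists in rank $n$. There the radical of one fundamental Weyl module would have to contain the next one. For $n\ge 3p-2$ it is too small.

Several of the tools are well known in this subject. The functor $\Phi$ of Section \ref{sec:functor} is studied in \cite{And18}. The use of $\St^{\otimes3}$ in Proposition \ref{prop:psi} goes back to \cite{And01,KN}. Levi subgroups are used in \cite{BNPS2} to transport a failure of (1) or (2) to higher rank. What we add is that a failure of (2) can turn into a failure of (4) when the rank is increased.

Our results leave some natural questions:
\begin{itemize}
\item Does (4) fail in characteristic $2$, or in type $A$?
\item Is $3p-2$ the smallest rank in which (4) fails in type $C$?
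\end{itemize}
We also make no claim about the Humphreys--Verma conjecture, which asks only that projective indecomposable $G_1$-modules lift to $G$ in some way.

\subsection*{Outline}
Section \ref{sec:notation} fixes notation and states the results that we quote. Section \ref{sec:functor} introduces the functor $\Psi$. In Section \ref{sec:rankp} we compute the sum formula for seven Weyl modules of $\Sp_{2p}$, construct the key embedding, and prove Theorem \ref{thm:second}. Theorem \ref{thm:main} is proved in Section \ref{sec:higher}.

\section{Notation}\label{sec:notation}

\begin{center}
\fbox{From now on $p$ is odd and $G=\Sp_{2n}(K)$.}
\end{center}

All modules are rational and finite-dimensional, and $V$ is the natural module. Our general reference is \cite{Jan}.

The weight lattice is $P=\mathbb Z^n$, with basis $\eps_1,\dots,\eps_n$. The simple roots are $\alpha_i=\eps_i-\eps_{i+1}$ for $i<n$ and $\alpha_n=2\eps_n$. We have $\omega_j=\eps_1+\dots+\eps_j$ and $\rho=(n,\dots,2,1)$, and we put $\omega_0=0$. The relation $\xi\le\xi'$ holds if and only if all partial sums of $\xi'-\xi$ are non-negative and the total sum is even. In particular, the dominant weights $\le\omega_j$ are $\omega_j,\omega_{j-2},\dots$.

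We write $L(\kappa)$, $\Delta(\kappa)$, $\nabla(\kappa)$ and $T(\kappa)$ for the simple, Weyl, induced and indecomposable tilting modules, and $\chi(\kappa)=\ch\Delta(\kappa)$. Since $w_0=-1$, simple modules and tilting modules are self-dual.

Modules with a good filtration are closed under tensor products and direct summands, and so are modules with a Weyl filtration. A module $M$ has a good filtration if and only if $H^1(G,M\otimes\nabla(\nu))=0$ for all dominant $\nu$. See \cite[II.4.16, II.4.21]{Jan} and \cite{Mat}. The module $V\otimes\Delta(\kappa)$ has a Weyl filtration whose factors are the $\Delta(\kappa\pm\eps_i)$ with $\kappa\pm\eps_i$ dominant. Each occurs once, and larger weights occur lower in the filtration.

The following observation is used twice, once in each rank.

\begin{lem}\label{lem:max}
Suppose that $M$ has a Weyl filtration and that $\nu$ is a maximal weight of $M$. Then every nonzero vector of weight $\nu$ generates a submodule isomorphic to $\Delta(\nu)$.
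\end{lem}

\begin{proof}
We have $\mathrm{Ext}^1_G(\Delta(\nu),\Delta(\nu'))=0$ unless $\nu<\nu'$. So the filtration can be reordered to begin with a direct sum of copies of $\Delta(\nu)$, and this submodule contains the whole weight space $M_\nu$.
\end{proof}

The Jantzen filtration $\Delta(\kappa)\supset\Delta(\kappa)^1\supset\Delta(\kappa)^2\supset\cdots$ has $\Delta(\kappa)^1=\rad\Delta(\kappa)$, and its layers are self-dual \cite[II.8.17--19]{Jan}. Put $J(\kappa):=\sum_{i>0}\ch\Delta(\kappa)^i$, and let $v_p$ be the $p$-adic valuation. The sum formula reads
\begin{equation}\label{eq:jsf}
J(\kappa)=\sum_{\alpha>0}\ \sum_{0<tp<\langle\kappa+\rho,\alpha^\vee\rangle}v_p(tp)\,\chi(s_{\alpha,tp}\cdot\kappa).
\end{equation}
If $J(\kappa)$ is a sum of distinct simple characters, then $\Delta(\kappa)^2=0$. In that case $\rad\Delta(\kappa)$ is self-dual and multiplicity-free, hence semisimple.

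Finally, we need the composition factors of the fundamental Weyl modules. Say that $a$ \emph{contains} $b$ if every nonzero $p$-adic digit of $b$ equals the corresponding digit of $a$.

\begin{thm}[Premet--Suprunenko \cite{PS}]\label{thm:PS}
Let $0\le i\le j\le n$ with $j-i$ even. Then $[\Delta(\omega_j):L(\omega_i)]$ is $1$ if $n+1-i$ contains $(j-i)/2$, and is $0$ otherwise.
\end{thm}

For $n=p$ this gives $\rad\Delta(\omega_2)=K$, the trivial module.

\section{The functor attached to a tilting object}\label{sec:functor}

For a $G$-module $M$ put $\Phi(M):=\Hom_{G_1}(\St,M)^{(-1)}$. The Steinberg module is simple, projective and injective over $G_1$. Hence $\Phi$ is exact, and there is a natural decomposition
\begin{equation}\label{eq:block}
M\simeq\bigl(\St\otimes\Phi(M)^{(1)}\bigr)\oplus M',
\end{equation}
where no composition factor of $M'$ has highest weight in $(p-1)\rho+pP$; see \cite[II.10.2--10.5]{Jan}. Clearly $\Phi(M\otimes N^{(1)})\simeq\Phi(M)\otimes N$, and $\Phi(M^*)\simeq\Phi(M)^*$.

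By \cite[II.3.19]{Jan} we have $\St\otimes\nabla(\nu)^{(1)}\simeq\nabla((p-1)\rho+p\nu)$, and likewise for Weyl modules. Since Weyl modules are indecomposable, $\Phi$ sends each of them to a Weyl module or to zero.

For a restricted weight $\kappa$, let $Y_\kappa:=T((p-1)\rho-\kappa)$ and define
\[
\Psi_\kappa(M):=\Phi(Y_\kappa\otimes M)\simeq\Hom_{G_1}(\St\otimes Y_\kappa,M)^{(-1)} .
\]

\begin{prop}\label{prop:psi}\hfill
\begin{enumerate}
\item[(a)] The functor $\Psi_\kappa$ is exact and preserves the existence of a Weyl filtration.
\item[(b)] If all weights of $M$ are $\le\xi$, then every weight $\nu$ of $\Psi_\kappa(M)$ satisfies $p\nu\le\xi-\kappa$.
\item[(c)] We have $\Psi_\kappa(L(\kappa)\otimes N^{(1)})\simeq N$ for every $G$-module $N$.
\item[(d)] If $L$ is simple and $\St\otimes L$ has a good filtration, then $\Psi_\kappa(L)$ is a tilting module.
\end{enumerate}
\end{prop}

\begin{proof}
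Part (a) follows from the remarks above. For (b), note that $(p-1)\rho+p\nu$ is a weight of $Y_\kappa\otimes M$ by \eqref{eq:block}, so it is $\le(p-1)\rho-\kappa+\xi$.

The module $Y_\kappa\otimes L(\kappa)$ has highest weight $(p-1)\rho$, with multiplicity one. So $\St$ occurs in it once, and by (b) no other $\St\otimes L(\nu)^{(1)}$ occurs. Hence $\Psi_\kappa(L(\kappa))=K$, which implies (c).

For (d), let $\nu$ be dominant and put $Z=\St\otimes\nabla(\nu)^{(1)}\otimes Y_\kappa\otimes L$. This module is injective over $G_1$, and $Z^{G_1}\simeq(\Psi_\kappa(L)\otimes\nabla(\nu))^{(1)}$. Therefore
\[
H^1(G,\Psi_\kappa(L)\otimes\nabla(\nu))\simeq H^1(G,Z).
\]
As $\St$ is self-dual, it is a direct summand of $\St^{\otimes3}$. So $Z$ is a direct summand of
\[
\bigl(\St\otimes\nabla(\nu)^{(1)}\bigr)\otimes\St\otimes Y_\kappa\otimes\bigl(\St\otimes L\bigr),
\]
which has a good filtration. Thus $H^1(G,Z)=0$, and $\Psi_\kappa(L)$ has a good filtration. It is self-dual, so it is tilting.
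\end{proof}

\section{Weyl modules in rank $p$}\label{sec:rankp}

\begin{center}
\fbox{In this section $n=p$, and $\mu$, $\lambda$ are the weights \eqref{eq:weights}.}
\end{center}

\subsection{Statements}
We put
\[
\sigma:=\mu+p\omega_2,\qquad \tau:=\sigma-\eps_2,\qquad\tau':=\sigma+\eps_3,\qquad\mu':=\mu+\eps_1 .
\]
Then $\lambda=\sigma-\alpha_2$ and $L(\sigma)\simeq L(\mu)\otimes L(\omega_2)^{(1)}$.

\begin{prop}\label{prop:weyl}\hfill
\begin{enumerate}
\item[(a)] We have $\Delta(\mu)=L(\mu)$ and $\rad\Delta(\sigma)\simeq L(\lambda)\oplus L(\mu)$.
\item[(b)] The simple module $L(\tau)$ is a submodule of $\Delta(\tau')$.
\end{enumerate}
\end{prop}

This is proved in Section \ref{sec:sum}. By (a), the module $N:=\Delta(\sigma)/L(\mu)$ is a non-split extension
\[
0\to L(\lambda)\to N\to L(\sigma)\to0 .
\]
The next result, proved in Section \ref{sec:embed}, shows that this sequence stays non-split under $\Psi_\mu$.

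\begin{thm}\label{thm:rankp}\hfill
\begin{enumerate}
\item[(a)] The module $N$ embeds in $V\otimes\Delta(\tau')$.
\item[(b)] The weight $\omega_2$ occurs in $\Psi_\mu(N)$. Every nonzero vector of this weight generates a copy of $\Delta(\omega_2)$, whose trivial submodule lies in $\Psi_\mu(L(\lambda))$.
\end{enumerate}
\end{thm}

\subsection{The sum formula}\label{sec:sum}
For an odd integer $m$ put
\[
z(m):=\tfrac12(pm+1),\qquad y(m):=|z(m)| .
\]
The map $y$ is a bijection from the odd integers onto the set $\Pi$ of positive integers congruent to $\pm\frac{p-1}2$ modulo $p$. We have
\[
y(-1)<y(1)<y(-3)<y(3)<\cdots,
\]
where $y(-1)=\frac{p-1}2$ and the successive differences are $1,p-1,1,p-1,\dots$. We call $m$ the \emph{label} of $y(m)$.

Let $I=\{-p-2,-p,\dots,p-2,p\}$. These are the labels of the $p+2$ smallest elements of $\Pi$. For $a>b$ in $I$, let $[a,b]$ be the dominant weight $\kappa$ such that the entries of $\kappa+\rho$ are the $y(m)$ with $m\in I\setminus\{a,b\}$. We call $a$ and $b$ the \emph{holes} of $\kappa$.

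\begin{lem}\label{lem:holes}
Let $\delta=(a-b)/2$ and $s=z(a)+z(b)$. Then
\begin{align*}
J([a,b])={}&\sum_{|s+2tp|>|s|}\pm v_p(tp)\,\chi([a+2t,b+2t])\\
&+\sum_{t>0}\pm\bigl(v_p(t+\delta)-v_p(t)\bigr)\,\chi([a+2t,b-2t]),
\end{align*}
where $t$ runs over integers and terms with a hole outside $I$ are omitted.
\end{lem}

\begin{proof}
Write $\langle x\rangle:=\chi(x-\rho)$. This expression is alternating under signed permutations of $x$. Let $x=[a,b]+\rho$. We have $s_{\alpha,tp}(x)=s_\alpha(x-tp\alpha)$. Moreover, for $t\geq 1$, the inequality $tp<\langle x,\alpha^\vee\rangle$ holds if and only if $\|x-tp\alpha\|<\|x\|$. So \eqref{eq:jsf} becomes
\begin{equation}\label{eq:jsf2}
J([a,b])=-\sum v_p(tp)\,\langle x-tp\alpha\rangle,
\end{equation}
summed over all roots $\alpha$ and all $t\ge1$ with $\|x-tp\alpha\|<\|x\|$.

The right hand side is alternating in $x$. Up to an overall sign, we may therefore replace each entry $y(m)$ by $z(m)$. Subtracting $tp\alpha$ then acts on labels as follows:
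\begin{itemize}
\item if $\alpha=\pm2\eps_i$, one label is shifted by $\mp4t$;
\item if $\alpha=\pm(\eps_i+\eps_j)$, two labels are shifted by $\mp2t$;
\item if $\alpha=\eps_i-\eps_j$, two labels are shifted by $2t$ in opposite directions.
\end{itemize}
The new labels lie in $I$, because $x-tp\alpha$ lies on the segment from $x$ to $s_\alpha x$. A term vanishes unless the new labels are distinct. The condition on the norm depends only on the new set of labels, and it forces this set to differ from the old one.

Suppose first that the sets differ in one element, so that a label $m$ is replaced by a hole $g$. This requires $m-g=\pm4t$. There is then one term coming from a root $\pm2\eps_i$. If the midpoint $(m+g)/2$ is one of the labels of $x$, there is exactly one more term, in which $m$ moves to the midpoint and the midpoint moves to $g$. The two terms have the same valuation and differ by a transposition, so they cancel. Otherwise the midpoint is the other hole. The new holes are then $a\pm2\delta$ and $b\pm2\delta$, with equal signs, and we obtain the terms of the first sum with $|t|=\delta$.

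Suppose next that two labels are replaced by $a$ and $b$. For $\alpha=\pm(\eps_i+\eps_j)$ these labels are $a+2t$ and $b+2t$, for some integer $t$ with $|t|\ne\delta$. This gives the remaining terms of the first sum. In both cases the condition on the norm is $|s+2tp|>|s|$.

For $\alpha=\eps_i-\eps_j$ the labels are $a+2t$ and $b-2t$, and the condition on the norm is $t>0$. They can be moved into the holes by shifting by $2t$ or by $2(t+\delta)$. The two results differ by a transposition, which gives the second sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weyl}]
The spacing of $\Pi$ shows that $\mu=[p,-p-2]$. The first three entries of $\mu+\rho$ are $y(-p)$, $y(p-2)$ and $y(2-p)$, and from this one reads off the holes of the other weights. Put $\eta:=[p-4,-p-2]$. We claim that the sum formulas are as follows.
\[
\begin{array}{c|c|c|l}
\kappa&\text{holes}&s&J(\kappa)\\ \hline
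\mu&[p,-p-2]&1-p&0\\
\eta&[p-4,-p-2]&1-3p&0\\
\lambda&[p,2-p]&1+p&\chi(\eta)\\
\sigma&[p-2,-p]&1-p&\chi(\lambda)-\chi(\eta)+\chi(\mu)\\ \hline
\mu'&[-p,-p-2]&1-p(p+1)&0\\
\tau&[p,p-2]&1+p(p-1)&2\chi(\mu')\\
\tau'&[2-p,-p]&1-p(p-1)&\chi(\tau)-\chi(\mu')
\end{array}
\]

In the first sum of Lemma \ref{lem:holes}, no value of $t$ contributes for $\mu$, $\eta$ or $\mu'$. The contributing values are $t=-2$ for $\lambda$, $t=\pm1$ for $\sigma$, $t=-p$ for $\tau$, and $t=-1,\,p-1$ for $\tau'$.

The second sum is empty except for $\sigma$ and $\tau'$, where only $t=1$ occurs. For $\sigma$ we have $\delta=p-1$, and the term is $\pm\chi(\mu)$. For $\tau'$ we have $\delta=1$, and the coefficient is $v_p(2)-v_p(1)=0$. This proves the table up to signs.

The two minus signs come from \eqref{eq:jsf2}. For $\tau'$, the relevant vector $x-tp\alpha$ begins with $(y(2-p),y(p),y(p-2))$, and a $3$-cycle turns it into $\mu'+\rho$. For $\sigma$ and $p\ge5$, the relevant vector begins with $(y(-p),y(p),y(2-p),y(p-2))$, and two transpositions turn it into $\eta+\rho$. For $p=3$ it is $(4,5,-2)$, which needs one transposition and one sign change. In each case the signed permutation has determinant $1$, so the term has sign $-1$. The other signs are forced, row by row, because $J(\kappa)$ is the character of a module.

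It follows that $\Delta(\mu)$, $\Delta(\eta)$ and $\Delta(\mu')$ are simple, and that $\rad\Delta(\lambda)=L(\eta)$. Hence $J(\sigma)=\ch L(\lambda)+\ch L(\mu)$, which proves (a).

Similarly, $\chi(\tau)=\ch L(\tau)+c\ch L(\mu')$ with $c\in\{1,2\}$. Thus
\[
J(\tau')=\ch L(\tau)+(c-1)\ch L(\mu').
\]
For either value of $c$ this is a sum of distinct simple characters. So $\rad\Delta(\tau')$ is semisimple and contains $L(\tau)$, which proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:rankp}}\label{sec:embed}
The weights $\kappa$ for which all entries of $\kappa+\rho$ lie in $\Pi$ form a union of linkage classes. This union contains $\tau$ but not $\sigma-\eps_1$. In the Weyl filtration of $V\otimes\Delta(\sigma)$, the only factor above $\Delta(\tau)=\Delta(\sigma-\eps_2)$ is $\Delta(\sigma-\eps_1)$. By the linkage principle, $\Delta(\tau)$ is therefore a quotient of $V\otimes\Delta(\sigma)$.

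Adjunction and Proposition \ref{prop:weyl}(b) now give a nonzero map
\[
f\colon\Delta(\sigma)\to V\otimes L(\tau)\subset V\otimes\Delta(\tau')=:X .
\]
The weight $\tau$ is not of the form $\mu\pm\eps_i$, so
\[
\Hom_G(L(\mu),V\otimes L(\tau))\simeq\Hom_G(V\otimes\Delta(\mu),L(\tau))=0 .
\]
Hence $f$ factors through $N$.

The module $X$ has a Weyl filtration and highest weight $\tau'+\eps_1=\lambda+\omega_2$. We have
\begin{equation}\label{eq:bound}
\lambda+\omega_2-\mu=(p+1,\,p,\,1,\,0,\dots,0).
\end{equation}
A dominant weight $\nu$ with $p\nu\le(p+1,p,1,0,\dots,0)$ has first entry at most $1$ and even sum at most $2$. So it is $0$ or $\omega_2$. By Proposition \ref{prop:psi}, the module $\Psi_\mu(X)$ has a Weyl filtration and all of its weights are $\le\omega_2$. By Lemma \ref{lem:max}, every nonzero vector of weight $\omega_2$ in $\Psi_\mu(X)$ generates a copy of $\Delta(\omega_2)$.

Now $\Psi_\mu(L(\sigma))\simeq L(\omega_2)$ by Proposition \ref{prop:psi}(c), while $\Delta(\omega_2)$ is not simple. So $L(\sigma)$ does not embed in $X$. The only proper nonzero quotient of $N$ is $L(\sigma)$, so $N\to X$ is injective. This proves (a).

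We obtain $\Psi_\mu(N)\subset\Psi_\mu(X)$ and an exact sequence
\[
0\to\Psi_\mu(L(\lambda))\to\Psi_\mu(N)\to L(\omega_2)\to0 .
\]
The weight $\omega_2$ occurs in the middle term, and any nonzero vector of this weight generates $\Delta(\omega_2)$. The trivial submodule of $\Delta(\omega_2)$ maps to zero in $L(\omega_2)$. This proves (b).\qed

\subsection{Proof of Theorem \ref{thm:second}}\label{sec:consequences}
(a) The module $T_0=T(2(p-1)\rho-\mu)$ is a direct summand of $\St\otimes Y_\mu$, since it has the same highest weight. So $\Psi':=\Hom_{G_1}(T_0,-)^{(-1)}$ is a direct summand of the functor $\Psi_\mu$. The projective cover of $L(\mu)$ is a $G_1$-summand of $T_0$ \cite[E.9]{Jan}. Hence $\Psi'(L(\mu))=K$ and $\Psi'(L(\sigma))\simeq L(\omega_2)$.

If $\Psi'(L(\lambda))$ were zero, then $\Psi'(N)\simeq L(\omega_2)$ would be a submodule of $\Psi_\mu(N)$. This contradicts Theorem \ref{thm:rankp}(b). So the $G_1$-head of the projective module $T_0$ contains both $L(\mu)$ and $L(\lambda)$, and $T_0$ is decomposable over $G_1$.

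(b) Let $X_0$ be the summand of $X$ belonging to the linkage classes of weights with all entries of $\kappa+\rho$ in $\Pi$. It contains $N$. Its Weyl factors arise by changing the sign of one label of $\tau'$, so they are $\Delta(\lambda+\omega_2)$, $\Delta(\sigma)$ and $\Delta(\lambda)$.

The last two have Weyl $p$-filtrations. Indeed, the composition factors $L(\lambda)$ and $L(\eta)$ of $\Delta(\lambda)$ are restricted. The submodules of $L(\mu)\otimes\Delta(\omega_2)^{(1)}$ are the modules $L(\mu)\otimes M^{(1)}$ with $M\subset\Delta(\omega_2)$. So this module has simple head $L(\sigma)$ and socle $L(\mu)$, and it is therefore isomorphic to $\Delta(\sigma)/L(\lambda)$.

Suppose that $\Delta(\lambda+\omega_2)$ has a Weyl $p$-filtration too. Then so does $X_0$. Intersect this filtration with $N$. Some factor $L(\kappa)\otimes\Delta(\nu)^{(1)}$ then has a submodule that is a subquotient of $N$ and has $L(\sigma)$ as a composition factor. Steinberg's tensor product theorem gives $\kappa=\mu$ and $\nu\ge\omega_2$, and \eqref{eq:bound} forces $\nu=\omega_2$. The submodule is then all of $L(\mu)\otimes\Delta(\omega_2)^{(1)}$. This is impossible, since $L(\mu)$ is not a composition factor of $N$.\qed

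\section{Passing to higher rank}\label{sec:higher}

\begin{center}
\fbox{In this section $n\ge3p-2$ and $m:=n-p$.}
\end{center}

Let $H\simeq\Sp_{2p}$ be the subgroup of $G$ with simple roots $\alpha_{m+1},\dots,\alpha_n$. The restriction $\bar\xi$ of a weight $\xi$ to $H$ consists of its last $p$ coordinates. Objects and functors for $H$ carry the letter $H$, and $\mu$, $\lambda$, $\sigma$ and $N$ keep their meaning from Section \ref{sec:rankp}.

\subsection{Truncation}
Fix a weight $\xi$, and consider the category of $G$-modules all of whose weights are $\le\xi$. For such a module $M$, let $M^\xi$ be the sum of the weight spaces whose first $m$ coordinates agree with those of $\xi$. This is an $H$-module, and $M\mapsto M^\xi$ is exact. We use the following standard properties \cite[II.2.11, II.5.21, E.12]{Jan}.
\begin{itemize}
\item Let $\kappa\le\xi$ be dominant. If the first $m$ coordinates of $\kappa$ and $\xi$ agree, the functor sends $L(\kappa)$, $\Delta(\kappa)$ and $T(\kappa)$ to $L_H(\bar\kappa)$, $\Delta_H(\bar\kappa)$ and $T_H(\bar\kappa)$. Otherwise it sends them to zero.
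\item If the weights of $M'$ are $\le\xi'$, then $(M\otimes M')^{\xi+\xi'}=M^\xi\otimes M'^{\,\xi'}$.
\item If $U\subset M^\xi$ is an $H$-submodule, then the $G$-submodule generated by $U$ has truncation $U$. This holds because the remaining positive root groups act trivially on $M^\xi$.
\end{itemize}

\begin{lem}\label{lem:trunc}
Let $\kappa$ be restricted and let $\nu$ be dominant. For modules $M$ with weights $\le\kappa+p\nu$, there is a natural isomorphism of $H$-modules
\[
\Psi_\kappa(M)^{\nu}\simeq\Psi^H_{\bar\kappa}\bigl(M^{\kappa+p\nu}\bigr).
\]
\end{lem}

\begin{proof}
The weights of $\Psi_\kappa(M)$ are $\le\nu$, by Proposition \ref{prop:psi}(b) and because $p$ is odd. Put $Z=Y_\kappa\otimes M$ and $\xi=(p-1)\rho+p\nu$. Since $\bar\rho=\rho_H$, we have $Z^\xi=Y^H_{\bar\kappa}\otimes M^{\kappa+p\nu}$. Truncating the decomposition \eqref{eq:block} of $Z$ gives
\[
Z^\xi\simeq\bigl(\St_H\otimes(\Phi(Z)^\nu)^{(1)}\bigr)\oplus Z'^{\,\xi}.
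\]
A composition factor of $Z'^{\,\xi}$ has the form $L_H(\bar\zeta)$, where $\zeta\not\equiv(p-1)\rho$ modulo $p$ and the first $m$ coordinates of $\zeta$ are those of $\xi$. These coordinates are congruent to those of $(p-1)\rho$, so $\bar\zeta\not\equiv(p-1)\rho_H$ modulo $p$. Hence $\Phi^H(Z'^{\,\xi})=0$, and $\Phi^H(Z^\xi)\simeq\Phi(Z)^\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By assumption $\lambda^+$ restricts to $\lambda$. Put
\[
\sigma^+:=\lambda^++\alpha_{m+2},\qquad\mu^+:=\sigma^+-p\omega_{m+2}.
\]
These weights restrict to $\sigma$ and $\mu$. The first $m$ coefficients of $\mu^+$, in the basis of fundamental weights, equal those of $\lambda^+$. So $\mu^+$ is restricted. We write $\Psi=\Psi_{\mu^+}$.

We first lift $N$ to $G$. The truncation of $\Delta(\sigma^+)$ at $\sigma^+$ is $\Delta_H(\sigma)$. Divide $\Delta(\sigma^+)$ by the submodule generated by $L_H(\mu)$, and then divide the result by its largest submodule with zero truncation. Call the quotient $N^+$. Its truncation is $N$.

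Every simple submodule of $N^+$ has nonzero truncation. This truncation must be the socle $L_H(\lambda)$ of $N$. Hence $L(\lambda^+)\subset N^+$, and this inclusion truncates to $L_H(\lambda)\subset N$.

All weights of $\Psi(N^+)$ are $\le\omega_{m+2}$. By Lemma \ref{lem:trunc}, the inclusion $\Psi(L(\lambda^+))\subset\Psi(N^+)$ truncates at $\omega_{m+2}$ to
\[
\Psi^H_\mu(L_H(\lambda))\subset\Psi^H_\mu(N).
\]
By Theorem \ref{thm:rankp}(b) there is a nonzero vector $v\in\Psi(N^+)$ of weight $\omega_{m+2}$. The $G$-submodule $D$ generated by $v$ is a quotient of $\Delta(\omega_{m+2})$. By the same theorem, the $H$-submodule generated by $v$ contains a nonzero $H$-invariant vector $w$ that lies in $\Psi(L(\lambda^+))$. As a vector in a $G$-module, $w$ has weight $\omega_m$. Thus
\begin{equation}\label{eq:w}
0\ne w\in D\cap\Psi(L(\lambda^+)).
\end{equation}

By Proposition \ref{prop:psi}(b), a dominant weight $\nu$ of $\Psi(L(\lambda^+))$ satisfies $p\nu\le p\omega_{m+2}-\alpha_{m+2}$. So $\nu<\omega_{m+2}$, and therefore $\nu\le\omega_m$. Hence $\omega_m$ is a maximal weight of $\Psi(L(\lambda^+))$.

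Now suppose that $\St\otimes L(\lambda^+)$ has a good filtration. By Proposition \ref{prop:psi}(d), the module $\Psi(L(\lambda^+))$ has a Weyl filtration. By Lemma \ref{lem:max}, the vector $w$ generates a copy of $\Delta(\omega_m)$. By \eqref{eq:w} this copy lies in $D$. So every composition factor of $\Delta(\omega_m)$ is a composition factor of $\Delta(\omega_{m+2})$.

Let $i=n-3p+2\ge0$. Then $n+1-i=3p-1$ has $p$-adic digits $(2,p-1)$. It contains $(m-i)/2=p-1$, whose digits are $(0,p-1)$. It does not contain $(m+2-i)/2=p$, whose digits are $(1,0)$. By Theorem \ref{thm:PS}, the module $L(\omega_i)$ is a composition factor of $\Delta(\omega_m)$ but not of $\Delta(\omega_{m+2})$. This contradiction completes the proof.\qed

\begin{ex}
Let $p=3$. For $\Sp_6$ we have $\mu=\omega_1$ and $\lambda=2\omega_1+\omega_2+\omega_3$. The Weyl module $\Delta(\sigma)$ has dimension $1344$. Its composition factors $L(\sigma)$, $L(\lambda)$ and $L(\mu)$ have dimensions $78$, $1260$ and $6$.

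For $\Sp_{14}$, the last step of the proof is a comparison of dimensions. If $\St\otimes L(2\omega_5+\omega_6+\omega_7)$ had a good filtration, then $\Delta(\omega_4)$ would be a subquotient of $\rad\Delta(\omega_6)$. The first module has dimension $910$, and the second has dimension $909$.
\end{ex}

\end{document}
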